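\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,bm}
\allowdisplaybreaks
\begin{document}
\title{Anomalous exponents of white-advected passive scalar with a mean
gradient beyond the first order in $1/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A passive scalar with a constant mean gradient is mixed by a Gaussian velocity
field that is white in time. It is proved that, for any velocity roughness and
in all sufficiently high dimensions $d$, each angular harmonic of a given
structure function has a scaling exponent with a complete asymptotic expansion
in $1/d$. All these exponents are calculated through order $1/d^2$, and that
of the triple correlation function through order $1/d^3$. The dependence on
the roughness is exact.
\end{abstract}
\maketitle

Let a scalar $\Theta$ be carried by an incompressible white-in-time velocity
$\bm v$ \cite{Kr} and smoothed by a molecular diffusivity $\kappa>0$:
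\begin{equation}
\partial_t\Theta+\bm v\cdot\nabla\Theta=\kappa\nabla^2\Theta,\qquad
\Theta=\bm g\cdot\bm r+\theta .
\end{equation}
The equation is read in the Stratonovich sense, and $\theta=0$ initially. The
constant gradient $\bm g$ feeds the fluctuations and singles out a direction,
so odd moments survive. Let the variance of velocity increments scale as
$r^\xi$, with $\xi=2-\gamma$ and $0<\gamma<2$. Gutman and Balkovsky \cite{GB}
found that $\Gamma=\langle\theta_1\theta_2\theta_3\rangle$ has the exponent
$1+\gamma-\Delta$, with $\Delta\approx2\xi/d$ at large $d$. They summed leading
logarithms by the method of \cite{CFKL}, where the even moments were treated to
the same order.

The exponents have also been studied at small $\xi$ \cite{GK,Pu}, at small
$\gamma$ \cite{PSS}, and numerically \cite{Pu,GLPP}. The renormalization group
covers all moments and angular harmonics \cite{RG} and has been carried to order
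$\xi^3$ \cite{AABKV}. That work contains the best information known to us on the
$1/d^2$ term: its first three Taylor coefficients in $\xi$, the third in
numerical form. All these calculations are formal or numerical. Theorems on this
model deal with second moments and with regularity thresholds for the initial
value problem \cite{DGP,BP}. Armstrong and Zahedi \cite{AZ} recently proved
anomalous scaling of absolute moments in a different model, a time-independent
flow, and identified the exponents to leading order in a small Hurst exponent. We
know of no earlier proof of anomalous stationary exponents in the white-in-time
model.

We write $\epsilon=1/d$, $\eta=\xi/(d-1)$, $p=2/\gamma$ and $q=p-1=\xi/\gamma$.
The velocity is Gaussian, with covariance
$V^{\alpha\beta}(\bm r_{12})\delta(t_1-t_2)$, where
\begin{equation}
V=\frac{\epsilon}{\gamma}\Big[w\,\hat1+\frac{rw'}{d-1}
\Big(\hat1-\frac{\bm r\bm r}{r^2}\Big)\Big],\qquad
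w(r)=c\int_1^\infty e^{-\tau r^2}\tau^{-1-\xi/2}d\tau .
\label{V}
\end{equation}
Each Gaussian in $w$ gives a nonnegative solenoidal spectrum, so $V$ is a true
covariance in every dimension. The constant $c$ is fixed by
$w(0)-w(r)=r^\xi+O(r^2)$. At $r\ll1$ the tensor $V(0)-V(\bm r)$ is then the eddy
diffusivity of \cite{GB}. The outer scale is $1$, and the diffusion scale is
$r_d=(2\gamma d\kappa)^{1/\xi}$.

The objects to be found are the harmonics $S_{nl}$ of the stationary structure
functions,
\begin{equation}
S_n=\lim_{t\to\infty}\big\langle[\Theta(\bm r)-\Theta(0)]^n\big\rangle
=\sum_l S_{nl}(r)\,|\bm g|^{n-l}Y_l ,\qquad n=l+2m,\quad l,m\ge0 .
\end{equation}
Here $Y_l$ is the zonal harmonic polynomial in $\bm g$ with leading term
$(\bm g\cdot\bm r/r)^l$. We shall prove the following statement.

\emph{Fix $n\ge2$, $l$ and $\gamma$. There is $d_0$ such that, for every
$d\ge d_0$, the limit defining $S_{nl}$ exists and is positive when $r$ and
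$r_d/r$ are small enough, and}
\begin{equation}
S_{nl}(r)=r^{\,l+m\gamma-\Delta_{nl}+o(1)}\qquad
\text{as } r\to0,\ r_d/r\to0 .
\label{claim}
\end{equation}
\emph{As $d\to\infty$, the number $\Delta_{nl}$ has a complete asymptotic
expansion, generated by (\ref{rec}). Its first terms are (\ref{D31}) and
(\ref{Dnl}).}

The triple correlation function is included. Indeed, homogeneity and the
symmetry $\theta(\bm r)\to-\theta(-\bm r)$ give
\begin{equation}
6\,\Gamma(0,0,\bm r)=S_3-3(\bm g\cdot\bm r)S_2+2(\bm g\cdot\bm r)^3 .
\label{Gam}
\end{equation}
At large $d$ the term $S_{31}$ dominates here when $\bm g\cdot\bm r\ne0$, so
$\Delta=\Delta_{31}$.

The correlation functions of $\Theta$ evolve under the operator \cite{Kr,GB}
\begin{equation}
\hat{\cal L}=\frac12\sum_{i,j}V^{\alpha\beta}(\bm r_{ij})
\nabla_i^\alpha\nabla_j^\beta+\kappa\sum_i\nabla_i^2 .
\end{equation}
It generates a diffusion of $n$ particles, any subset of which performs the
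diffusion of the same kind. On translation-invariant functions it equals
$-\sum_{i<j}K_{ij}^{\alpha\beta}\nabla_i^\alpha\nabla_j^\beta$. The tensor
$K_{ij}=K(\bm r_{ij})$ is given by (\ref{V}) with $w$ replaced by
$k(r)=w(0)-w(r)+r_d^\xi$, and we set $K_{ii}=0$.

The two-particle problem supplies convenient variables. On radial functions
$\hat{\cal L}=(\epsilon/\gamma)r^{1-d}\partial_r\,r^{d-1}k\,\partial_r$, and
therefore
\begin{equation}
\hat{\cal L}u_{ij}=1,\qquad u_{ij}=U(r_{ij}),\qquad
U(r)=\gamma\int_0^r\frac{\rho\,d\rho}{k(\rho)} .
\end{equation}
In the convective interval $U\approx r^\gamma$. We also use
$z_i=\bm h\cdot\bm r_i$, with the null vector $\bm h=(1,\mathrm i,0,\dots,0)$.
Both $u_{ij}-t$ and $z_i$ are martingales. Their covariation rates
$[F,G]=\hat{\cal L}(FG)-F\hat{\cal L}G-G\hat{\cal L}F$ are
\begin{gather}
[u_{12},u_{34}]=\frac{\gamma^2}{k_{12}k_{34}}\,
\bm r_{12}(K_{14}+K_{23}-K_{13}-K_{24})\bm r_{34},\nonumber\\
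[u_{12},z_3]=\frac{\gamma}{k_{12}}\,\bm r_{12}(K_{23}-K_{13})\bm h,\qquad
[z_1,z_2]=-\bm hK_{12}\bm h ,
\label{br}
\end{gather}
where labels may coincide. Put $t_d=r_d^\gamma$. Since $k$ increases,
$rk'\le2k$ and $k\le r^\xi+r_d^\xi$, we have for each pair
\begin{equation}
[u,u]=\frac{2\gamma\epsilon r^2}{k}\le4\epsilon u,\qquad
[z_{ij},\bar z_{ij}]\le C\epsilon(u+t_d)^q,\qquad r^2\le C(u+t_d)^p .
\label{bd}
\end{equation}
Constants $C$ never depend on $d$, $\kappa$, $r$ or $t$. For $d\ge4(j+1)$ and any
$u_*>0$, the first bound gives
$\hat{\cal L}(u+u_*)^{-j}\le-(j/2)(u+u_*)^{-j-1}$. Jensen's inequality then
yields, for any initial separation,
\begin{equation}
\mathbb E\,u(t+\tau)^{-j}\le(2/\tau)^j .
\label{neg}
\end{equation}

To pass to $n$ points, let $\bm r_\phi=r(\cos\phi,\sin\phi,0,\dots,0)$, and let
$\nu_t$ be the complex measure that evolves under the diffusion from
\begin{equation}
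\nu_{t_0}=\int_0^{2\pi}\frac{d\phi}{2\pi}\,e^{-\mathrm il\phi}
(\delta_{\bm r_\phi}-\delta_0)^{\otimes n},\qquad t_0=U(r).
\end{equation}
The origin of time is shifted for convenience. At all times $\nu_t$ is symmetric
in the particles and annihilates every function that is independent of one of
them. It also annihilates every monomial in $u,z,\bar z$ unless
$\deg_z-\deg_{\bar z}=l$.

Let $\Psi[f]$ be the sum, over all choices of $m$ disjoint pairs of labels, of
the product of $f(r_{ij})$ over the pairs and $z_i$ over the remaining labels.
Apply $\nabla_{\bm g}^{2m}$ to $\prod_i\bm g\cdot\bm r_i$ and set $\bm g=\bm h$.
This isolates the harmonic $l$. Under $\nu_t$ we may replace
$\bm r_i\cdot\bm r_j$ by $-r_{ij}^2/2$, so
$S_{nl}=c_{nl}\lim\nu_t(\Psi[-r^2/2])$ with
$c_{nl}=\prod_{j=1}^m(d+2l+2j-2)^{-1}$. Next,
$r^2/2=k(\infty)u/\gamma-\gamma^{-1}\int_0^uw\,du$, and the last integral is a
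constant plus a rapidly decreasing function of $u$. Terms containing the constant
are annihilated. Terms containing the decreasing function vanish as $t\to\infty$,
by (\ref{neg}). Hence
\begin{equation}
S_{nl}=c_{nl}\,[-k(\infty)/\gamma]^m\lim_{t\to\infty}\nu_t(\Psi[U]) .
\label{S}
\end{equation}
For the pair function this gives $S_{20}=2k(\infty)U(r)/(\gamma d)$, which scales
normally.

At $d=\infty$ all $u_{ij}$ grow at unit rate, and the particles approach a regular
simplex \cite{CFKL}. In the spirit of the Lagrangian theory of zero modes
\cite{slow}, we describe the deviation from it by
\begin{equation}
s=\ln t,\qquad y_{ij}=u_{ij}/t-1,\qquad x_i=z_i/t^{1/\gamma}.
\end{equation}
If $F(x,y)$ is a homogeneous polynomial of degree $l$ in $x$, then
\begin{equation}
\frac{d}{ds}\nu_t(F)=-\nu_t\big((l/\gamma+{\cal N}-\epsilon{\cal A}_t)F\big),
\qquad {\cal N}=\sum_{i<j}y_{ij}\frac{\partial}{\partial y_{ij}} .
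\label{ev}
\end{equation}
Here $\epsilon{\cal A}_t$ is the second-order operator defined by (\ref{br}). It
depends on $t$ and $\kappa$ only through the rescaled profile
\begin{equation}
t^{-q}k(t^{1/\gamma}\rho)=(t_d/t)^q
+c\int_{t^p}^\infty(1-e^{-\tau\rho^2})\tau^{-1-\xi/2}d\tau .
\label{prof}
\end{equation}
On compact sets of $y_{ij}>-1$, its coefficients and their derivatives are thus
continuous in $(t,t_d/t)\in[0,1]^2$. At the corner $(0,0)$ we obtain the
scale-invariant operator ${\cal A}={\cal A}^0+\eta{\cal A}^1$, in which $k=u^q$,
$r^2=u^p$ and $u=1+y$.

Give each $y$ the weight $1$ and each $x$ or $\bar x$ the weight $1/\gamma$, and
put $\lambda_0=m+l/\gamma$. Call a monomial \emph{perfect} if it has $l$ factors
$x$ and $m$ factors $y$ and contains each label once. Let $\{F\}$ be the sum of
the Taylor coefficients of the perfect monomials in $F$. A monomial that $\nu_t$
does not annihilate has $l+j$ factors $x$, $j$ factors $\bar x$ and at least
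$m-j$ factors $y$. Since $2/\gamma>1$, its weight exceeds $\lambda_0$ unless it is
perfect. Consequently
\begin{equation}
\nu_t(F)=\{F\}\,\nu_t(\psi_0)\quad
\text{for polynomials $F$ whose monomials have weight}\le\lambda_0 .
\label{star}
\end{equation}
Here $\psi_0=x_1\cdots x_l\,y_{l+1,l+2}\cdots y_{n-1,n}$. We make $\psi_0$
translation invariant by adding monomials that miss a label. For $m\ge1$ replace
$x_i$ by $x_i-x_n$, and for $m=0$ take
$-\frac12(x_1-x_2)^2\prod_{i\ge3}(x_i-x_1)$.

Let ${\cal R}$ multiply terms of degree $j>m$ in $y$ by $1/(j-m)$ and delete all
other terms. We define formal series $\psi$ and $\mu$ in $\epsilon$ and $y$,
treating $\eta$ as a parameter, by
\begin{equation}
\psi=\psi_0+{\cal R}(\epsilon{\cal A}-\mu)\psi,\qquad
\mu=\epsilon\{{\cal A}\psi\} .
\label{rec}
\end{equation}
Then $({\cal N}-m+\mu-\epsilon{\cal A})\psi$ has degree at most $m$ in $y$ and
zero value of $\{\cdot\}$, so $\nu_t$ annihilates it. We show below that
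$\gamma\mu$ is the asymptotic series of $\Delta_{nl}$. With
$\psi_1={\cal RA}\psi_0$ and $\mu_1=\{{\cal A}\psi_0\}$,
\begin{equation}
\mu=\epsilon\mu_1+\epsilon^2\{{\cal A}\psi_1\}
+\epsilon^3\{{\cal AR}({\cal A}-\mu_1)\psi_1\}+\dots
\label{mu}
\end{equation}
Each coefficient is a finite sum, because ${\cal A}$ lowers the degree by at most
two. In computing it we may permute labels and drop functions that miss a label,
since ${\cal A}$ and ${\cal R}$ respect both operations. We write $\simeq$ for
equality in this sense.

We start with $n=3$, $l=1$. Number the sides of the triangle by the opposite
vertices, and let $\beta(y_1,y_2,y_3)$ stand for $(x_2-x_3)\beta$. Exchanging
$y_2$ and $y_3$ then changes the sign, and
$\{\beta\}=(\partial_2-\partial_3)\beta(0)$. From (\ref{br}),
\begin{align}
{\cal A}\psi_0\simeq{}&2u_1^{-q}u_2^q+\eta\big(2u_1^{-q}u_2^q
+u_1^{-1}u_2^{-q}u_3^p-u_1^qu_2^{-q}-u_1^{-1}u_2\big),\label{A0}\\
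p{\cal A}^0y_1^iy_2^j\simeq{}&2i(i-1)u_1y_1^{i-2}y_2^j
+2j(j-1)u_2y_1^iy_2^{j-2}+ij\,G\,y_1^{i-1}y_2^{j-1}\nonumber\\
&+2pi\,y_1^{i-1}y_2^j+pj\,y_1^{j-1}y_2^i\,(k_1+k_2-k_3)/k_1,\label{Aij}\\
G={}&\frac{(k_1+k_2-k_3)(u_1^p+u_2^p-u_3^p)}{k_1k_2}
=1+p(y_1+y_2)-(p+q)y_3+\dots\label{G}
\end{align}
In the last term of (\ref{Aij}) the labels $1$ and $2$ have been exchanged.
Equation (\ref{A0}) gives $\mu_1=2q+\eta(q-2)$.

The functional $I(\beta)=p\{{\cal A}^0{\cal R}\beta\}$ sees only degrees two and
three. It is odd under $y_2\leftrightarrow y_3$, and
\begin{equation}
I(y_2^2)=4,\quad I(y_1y_2)=6q+5,\quad I(y_2^3)=6,\quad I(y_1y_2^2)=1,\quad
I(y_1^2y_2)=2,\quad I(y_2^2y_3)=-1 .
\end{equation}
The first five values follow from (\ref{Aij}). The last follows from
$(y_1-y_2)(y_1-y_3)(y_2-y_3)\simeq0$, which holds because the sides of a triangle
add up to zero. For $e_1+e_2+e_3=0$ these values give
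\[
I(u_1^{e_1}u_2^{e_2}u_3^{e_3})
=\tfrac34(e_2-e_3)\big[e_1^2+e_2^2+e_3^2+(8q+6)e_1\big].
\]
Applying this to (\ref{A0}), we find
\begin{equation}
p\{{\cal A}^0\psi_1\}=-9pq^2+\tfrac34\eta\,(8+22q+4q^2-6q^3).
\label{m2a}
\end{equation}

In the remaining terms through order $\epsilon^3$ we need $\psi_1$ only at
$\eta=0$:
\begin{equation}
\psi_1\simeq\sum_{j\ge1,\ i+j\ge2}\frac{2}{i+j-1}\binom{-q}{i}\binom qj
y_1^iy_2^j .
\label{psi1}
\end{equation}
In ${\cal A}^1$, the bracket $[u_1,u_2]$ contributes
$-\gamma|\bm r_{12}\wedge\bm r_{13}|^2/(k_1k_2u_3)$. The bracket $[u_2,x_2-x_3]$
contributes $(x_1-2x_2+x_3)/2$ at $y=0$, and $[u_a,u_a]$ and $[u_1,x_2-x_3]$
contribute nothing. So $\{{\cal A}^1\,\cdot\,\}$ equals $-2$ on $y_2^2$,
$\frac12+\frac34\gamma(q-1)$ on $y_1y_2$ and $-\frac32\gamma$ on $y_1y_2^2$. It
vanishes on the other monomials of (\ref{psi1}). Therefore
\begin{equation}
\{{\cal A}^1\psi_1\}=2q-3q^2-\tfrac34\gamma q^2(q-1).
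\label{m2b}
\end{equation}

For the third term of (\ref{mu}) we need $I_{ij}=I(p{\cal A}^0y_1^iy_2^j)$, which
vanishes for $i+j>5$. Expanding (\ref{Aij}) through degree three gives
\begin{gather*}
I_{02}=18qp^2,\qquad I_{11}=qp\,(\tfrac{15}2-9q),\\
I_{03}=12(q^2+q+4),\qquad I_{12}=32q^2+98q+56,\qquad I_{21}=64q^2+136q+64,\\
I_{04}=240,\qquad I_{13}=117q+126,\qquad I_{22}=42q+66,\qquad I_{31}=108q+114,\\
I_{05}=240,\qquad I_{14}=48,\qquad I_{23}=54,\qquad I_{32}=24,\qquad I_{41}=48 .
\end{gather*}
Summation with the coefficients of (\ref{psi1}) yields
\[
I({\cal A}^0\psi_1)=\tfrac14q^2(153q^2+141q-2),\qquad
I(\psi_1)=-\tfrac12q(21q^2+15q+4).
\]
The third term of (\ref{mu}) is $\epsilon^3[I({\cal A}^0\psi_1)-2qI(\psi_1)]/p$.
Together with (\ref{m2a}) and (\ref{m2b}) this gives
\[
\mu=\epsilon[2q+\eta(q-2)]+\epsilon^2\big[-9q^2+\eta(6+\tfrac{25}2q-9q^2)\big]
+\epsilon^3\frac{q^2(237q^2+201q+14)}{4p}+O(\epsilon^4).
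\]
Substituting $\eta=\xi/(d-1)$, we obtain for the triple correlation function
\begin{equation}
\Delta_{31}=\frac{2\xi}{d}-\frac1{d^2}\Big[4\xi+\frac{3\xi^2(1+\xi)}{\gamma}\Big]
+\frac1{d^3}\Big[8\xi+\frac{45\xi^2}{4}+\frac{129\xi^3}{8\gamma}
+\frac{237\xi^4}{8\gamma^2}\Big]+O(d^{-4}).
\label{D31}
\end{equation}

For general $n$, the function ${\cal A}\psi_0$ is a sum over pairs of factors of
$\psi_0$. Brackets between variables with disjoint labels do not lower the degree
in $y$. Indeed, $[u_{12},u_{34}]$ vanishes to second order at $y=0$, and
$[u_{12},z_3]$ to first order. In $\{{\cal A}\psi_1\}$ the second operator must
lower the degree, so it acts only on the labels touched by the first. Hence
\begin{equation}
\Delta_{nl}=\binom m2\Delta_{40}+ml\,\Delta_{31}+\binom l2\Delta_{22}+O(d^{-3}).
\label{cl}
\end{equation}
Since ${\cal A}x_1x_2=\eta(x_1-x_2)^2/(\gamma u_{12})$, we have
$\Delta_{22}=-2\xi/d^2+O(d^{-3})$.

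To find $\Delta_{40}$, put $D_j=y_{14}^j+y_{23}^j-y_{13}^j-y_{24}^j$. Then
\begin{equation}
{\cal A}^0y_{12}y_{34}=\frac{q}{(u_{12}u_{34})^{q}}\Big[D_1^2
+\frac{2q-1}{2}D_1D_2+\frac{(q-1)^2}{3}D_1D_3+\frac{q(q-1)}{4}D_2^2+O(y^5)\Big],
\label{A4}
\end{equation}
and so $\{{\cal A}^0\psi_0\}=4q$. The difference
$({\cal A}^1-{\cal A}^0)y_{12}y_{34}$ consists of four terms related by
permutations, and
\[
\{{\cal A}^1\psi_0\}=4q-\gamma\Big\{
\frac{(r_{12}^2+r_{14}^2-r_{24}^2)(r_{34}^2+r_{14}^2-r_{13}^2)}
{k_{12}k_{34}u_{14}}\Big\}=4q-\gamma(1+p^2).
\]
In $p{\cal A}^0$ the coefficient of $\partial^2/\partial y_{12}^2$ is $2u_{12}$,
and that of the mixed derivative in two adjacent sides is $G$. Up to
permutations, the nonzero values of $p\{{\cal A}^0\,\cdot\,\}$ in degrees three
and four are therefore
\[
\begin{array}{ccccccc}
y_{12}^2y_{34}&\ y_{12}y_{13}y_{34}\ &\ y_{12}y_{13}y_{14}\ &\ y_{12}^3y_{34}\ &
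\ y_{12}y_{34}y_{13}^2\ &\ y_{12}^2y_{34}y_{13}\ &\ y_{12}y_{34}y_{13}y_{14}\\
4&2p&-3(p+q)&12&4&2&1
\end{array}
\]
On the cubic part of (\ref{A4}) this functional gives $-8q(8q^2+3q+1)$, and on
the quartic part $8q(3q^2-q+2)$. The operator ${\cal R}$ halves the latter, so
$p\{{\cal A}^0\psi_1\}=-4q^2(13q+7)$ at $\eta=0$. Thus
\[
\Delta_{40}=\frac{4\xi}{d}
-\frac1{d^2}\Big[8\xi+6\xi^2+\xi^3+\frac{26\xi^3}{\gamma}\Big]+O(d^{-3}),
\]
and (\ref{cl}) becomes
\begin{align}
\Delta_{nl}={}&\frac{(n-l)(n+l-2)\,\xi}{2d}
-\frac1{d^2}\bigg([n(n-2)+l]\,\xi+\frac34(n-l)(n-2)\,\xi^2\nonumber\\
&+\frac{n-l}{8}\Big[n-l-2+\frac{26(n-2)-8l}{\gamma}\Big]\xi^3\bigg)+O(d^{-3}).
\label{Dnl}
\end{align}

These formulas can be tested against independent work. The terms of (\ref{D31})
linear in $\xi$ agree with the known value $2\xi/(d+2)$ \cite{Pu,RG}. The exponent
tabulated in \cite{AABKV} is $l\xi/2-\Delta_{nl}$ in our notation. Its $\xi$ and
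$\xi^2$ terms, given in Eq.~(16) of the first paper in \cite{AABKV}, coincide with
those of (\ref{Dnl}). Its $\xi^3/d^2$ coefficient was found there numerically as
$(n-l)[1.74988(n-2)-0.624916\,l]$, while (\ref{Dnl}) gives
$(n-l)[\frac74(n-2)-\frac58l]$.

It remains to prove that the formal series describes the true statistics. The idea
is that $\nu_t(\psi)$ obeys an almost closed equation, while the rest of the
measure decays faster. We control the rest by a weighted total variation norm and
the standard device of an invariant cone.

Fix an even $M\ge2\lambda_0+2$. From now on $\psi$ and $\mu$ are truncated after
order $\epsilon^M$, $\psi$ is also truncated after degree $M+1$ in $y$, and
$\lambda=\lambda_0-\mu$. The variables $y_{ij}$ and $x_i-x_j$ form a Markov
process, and we regard $\nu_t$ as a measure on them. With $|y|=\max|y_{ij}|$ and
$|x|=\max|x_i-x_j|$, put
\[
W=\epsilon^{M/2}+|x|^M+|y|^M+|y|^{M'},\qquad \omega=\epsilon^{(M-m-l)/2},\qquad
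a(s)=\nu_t(\psi),\qquad b(s)=|\nu_t|(W).
\]
The number $a$ is real by reflection symmetry. For $t\ge t_d$, (\ref{bd}) gives
$|x|\le C(1+|y|)^{1/\gamma}$. We can therefore fix $M'>M+qM$ so large that every
test function used below is $o(W)$ at infinity. Note that
\begin{equation}
|x|^l|y|^m\le CW/\omega,\qquad |a-\nu_t(\psi_0)|\le C\epsilon b/\omega .
\label{el}
\end{equation}
Three estimates are needed.

(i) \emph{For $t\ge t_d$ and every $T\ge0$,}
\begin{equation}
\mathbb E\,W(s+T)\le C\big(e^{-MT/2}W(s)+\epsilon^{M/2}\big),
\qquad\text{hence}\quad b(s+T)\le Cb(s).
\label{E1}
\end{equation}
The first bound in (\ref{bd}) gives $\|u(t')\|_j\le C(u(t)+t')$ for $t'\ge t$ and
each fixed $j$, where $\|\cdot\|_j$ is the $L^j$ norm over trajectories. Apply the
Burkholder--Davis--Gundy inequality to the martingales $u_{ij}-t$ and $z_{ij}$.
With $x,y$ the values at time $s$, it gives
\begin{equation}
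\|y(s+T)\|_j\le C(e^{-T}|y|+\sqrt\epsilon),\qquad
\|x(s+T)\|_j\le C\big(e^{-T/\gamma}|x|+\sqrt\epsilon\,(1+e^{-T}|y|)^{q/2}\big).
\label{mom}
\end{equation}
Since $1/\gamma>1/2$, (\ref{E1}) follows.

(ii) Let $\sigma$ be the $C^m$ norm on $|y|\le1/2$ of the coefficients of
${\cal A}_t-{\cal A}$, viewed as polynomials in $x$. By (\ref{prof}), $\sigma$ is
bounded for $t_d\le t\le1$ and tends to zero as $t\to0$, $t_d/t\to0$. \emph{In
this range}
\begin{equation}
|da/ds+\lambda a|\le C\epsilon\,(1+\sigma/\omega)\,b .
\label{E2}
\end{equation}
By (\ref{ev}), the left side is the modulus of $\nu_t$ applied to
$({\cal N}-m+\mu-\epsilon{\cal A})\psi-\epsilon({\cal A}_t-{\cal A})\psi$.
Consider first $|y|\le1/2$, where $|x|\le C$. By (\ref{rec}), the first term is a
polynomial annihilated by $\nu_t$ plus $O(\epsilon|y|^M+\epsilon^{M+1})$. From the
second term subtract its Taylor polynomial of degree $m-1$ in $y$, which is
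annihilated by (\ref{star}). What remains is
$O(\epsilon\sigma|x|^l|y|^m)=O(\epsilon\sigma W/\omega)$. On $|y|>1/2$, both terms
and both subtracted polynomials are $O(\epsilon W)$. This follows from (\ref{bd})
and the Cauchy--Schwarz inequality for brackets, and completes the proof of
(\ref{E2}).

(iii) \emph{There is $T\ge1$ such that, for all large $d$ and
$t_d\le t\le e^{-T}$,}
\begin{equation}
b(s+T)\le C\omega|a(s)|+\tfrac14e^{-\lambda_0T}b(s).
\label{E3}
\end{equation}
To prove this, use the coordinates $X=(x_i-x_n,\,y_{ij})/\sqrt\epsilon$ and the
weight $\hat W=\epsilon^{-M/2}W$. The drift is exactly $-BX$, where $B$ is
diagonal with entries $1/\gamma$ and $1$. On any fixed ball, the diffusion matrix
and its derivatives converge as $d\to\infty$ to those of a matrix independent of
$X$. We read this matrix off (\ref{br}) at the regular simplex. The mixed block
vanishes. The blocks for ${\rm Re}\,x$ and ${\rm Im}\,x$ are positive multiples of
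$1+\delta_{ij}$. The $y$ block is a positive multiple of the matrix with $4$ on
the diagonal, $1$ for adjacent sides and $0$ otherwise. That matrix equals
$2\cdot\hat1+E^{\sf T}E$, with $E$ the incidence matrix of the complete graph. So
the limit is positive definite, uniformly over the compact family (\ref{prof}).

Laws of diffusions converge weakly when the coefficients converge locally
uniformly and the limiting martingale problem is well posed \cite{SV}. Hence the
transition probability from $X$ over time $T$ tends to a Gaussian measure
${\cal G}(e^{-BT}X)$ with mean $e^{-BT}X$. Its covariance does not depend on $X$
and is bounded above and below uniformly in $T\ge1$. The transition densities have
unit mass and solve locally uniformly parabolic equations with smooth
coefficients. By interior estimates \cite{LSU} they are locally equicontinuous at
time $T$, and (\ref{mom}) controls their tails. The convergence therefore holds in
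the $\hat W$-weighted variation norm. By compactness it is uniform for
$|X|\le\rho$, with any fixed $\rho$, and over the family (\ref{prof}).

Taylor's formula in the mean $Z$ gives
${\cal G}(Z)=\sum_{|\alpha|<M}Z^\alpha{\cal G}_\alpha+O(|Z|^M)$ in the variation
norm with weight $1+|X|^M$, and the ${\cal G}_\alpha$ are bounded in that norm.
Normalize $|\nu_t|(\hat W)=1$ and split $\nu_t$ at $|X|=\rho$. By (\ref{E1}), the
outer part evolves into a measure of norm at most $C(e^{-MT/2}+\rho^{-M})$. The
inner part $\nu^{\rm in}$ evolves into one of norm at most
\[
C\sum_{|\alpha|<M}e^{-\lambda_\alpha T}|\nu^{\rm in}(X^\alpha)|+Ce^{-MT/2}+o(1)
\qquad(d\to\infty),
\]
where $\lambda_\alpha$ is the weight of $X^\alpha$. The weights form a discrete
set, so the terms with $\lambda_\alpha>\lambda_0$ add up to
$O(e^{-(\lambda_0+\upsilon)T})$ for some $\upsilon\in(0,1]$. In the other terms,
replacing $\nu^{\rm in}$ by $\nu_t$ costs $C/\rho$, and (\ref{star}) applies.
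Removing the normalization, we obtain
\[
b(s+T)\le C\omega|\nu_t(\psi_0)|
+\big(Ce^{-(\lambda_0+\upsilon)T}+C/\rho+o(1)\big)b(s),
\]
with $C$ independent of $T$ and $\rho$. Choose $T$ large, then $\rho$, then $d$,
and use (\ref{el}). This proves (\ref{E3}). From here on $T$ is fixed.

We now iterate these estimates through the convective interval. Let $a_j,b_j$ be
the values at $t_j=t_0e^{jT}$, let $\sigma_j$ be the supremum of $\sigma$ on
$[t_j,t_{j+1}]$, and let $J$ be the last index with $t_J\le1$. By (\ref{E1}) and
(\ref{E2}),
\begin{equation}
|a_{j+1}-e^{-\lambda T}a_j|\le C\epsilon(1+\sigma_j/\omega)b_j .
\label{step}
\end{equation}
Initially $b_0\le C$ and $a_0=(-2)^m(r/t_0^{1/\gamma})^l+O(\epsilon)$, where
$t_0/r^\gamma\to1$ in the limit (\ref{claim}). At fixed $d$, take $r$ and $r_d/r$
so small that $\sigma_j\le\omega$ for $j\le j_0=\lceil\log_2(1/\omega)\rceil$.

Suppose that $b_j\le C(\omega+2^{-j})|a_j|$. The right side of (\ref{step}) is
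then $O(\epsilon|a_j|)$. For large $d$, the sign of $a_j$ is therefore preserved
and $|a_{j+1}|\ge\frac12e^{-\lambda_0T}|a_j|$. Now (\ref{E3}) gives
$b_{j+1}/|a_{j+1}|\le C\omega+\frac12b_j/|a_j|$, with $C$ independent of the
constant in the hypothesis. The induction closes. Thus $(-1)^ma_j>0$ for all
$j\le J$, and beyond $j_0$
\begin{equation}
b_j\le C\omega|a_j|,\qquad
a_{j+1}/a_j=e^{-\lambda T}+O\big(\epsilon(\omega+\sigma_j)\big).
\label{cone}
\end{equation}

To see that an exact exponent exists, fix a large $d$. Take any sequence of
$(r,\kappa,j)$ with $j\to\infty$, $t_j\to0$ and $r_d/r\to0$. For each integer $i$,
the measures $\nu_{t_{j+i}}/a_j$ have bounded norm $b$, by (\ref{cone}). By
(\ref{neg}) they are tight on the set where all $u>0$, so we may pass to a
subsequential limit. On that set the coefficients converge to the smooth
scale-invariant ones. The limiting diffusion neither explodes nor reaches $u=0$,
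because $u-t$ is a martingale and $1/u$ a supermartingale. The transition
probabilities therefore converge \cite{SV}. The limit is a solution of the
scale-invariant evolution for $-\infty<s<\infty$. It obeys (\ref{star}) for
translation-invariant $F$, and it has $a_0=1$ and $b_i\le|a_i|$ for all $i$.

There is only one such solution. Estimates (i)--(iii) hold with $\sigma=0$ for any
solution of the scale-invariant evolution that obeys (\ref{star}) and has finite
$b$. For large $d$ they imply
\begin{align*}
b_i\le|a_i|\ &\Longrightarrow\ b_{i+1}\le|a_{i+1}|\ \text{ and }\
|a_{i+1}|\ge\tfrac12e^{-\lambda_0T}|a_i|,\\
b_i>|a_i|\ &\Longrightarrow\ b_{i+1}\le\tfrac13e^{-\lambda_0T}b_i .
\end{align*}
By the first line, each limit solution has $b_{-i}\le(2e^{\lambda_0T})^i$ for
$i\ge0$. The difference of two of them has $a_0=0$. If its $b_0$ were positive,
the first line would force $b_{-i}>|a_{-i}|$ for all $i\ge0$. The second line
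would then give $b_{-i}\ge(3e^{\lambda_0T})^ib_0$, a contradiction.

Hence $a_{j+1}/a_j$ tends to the same number $e^{-\Lambda T}$ along all such
sequences, and $\Lambda=\lambda+O(\epsilon\omega)$ by (\ref{cone}). The steps near
$j=0$ and $j=J$ contribute a bounded factor, and $JT=-\gamma\ln r+O(1)$.
Therefore
\begin{equation}
(-1)^ma_J=r^{\gamma\Lambda+o(1)} .
\label{aJ}
\end{equation}

The last step is the passage through the outer scale, which must not cancel the
amplitude. Let $N$ be the number of terms in $\Psi$. Then
$\nu_t(\Psi[U])=\nu_t(\Psi[U-t])=Nt^{\lambda_0}\nu_t(\psi_0)$. All factors of
$\Psi[U-t]$ are martingales, so $d\nu_t(\Psi[U])/dt=\nu_t(\Phi)$. Here $\Phi$ is
the sum of all terms obtained by replacing two factors with their bracket. We make
$\Phi$ translation invariant by subtracting from each remaining $z_i$ the
coordinate of a particle in the bracket. This does not change $\nu_t(\Phi)$.

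The two factors have disjoint labels, so $K$ may be replaced by $-V$ in
(\ref{br}). The brackets thus decrease faster than any power when all $u$ are
large. If some $u\le1$, we bound them by (\ref{bd}) instead. For $t\ge t_J$ and
any fixed $j$ this gives
\[
|\Phi|\le C_j\,\epsilon\,[t(1+|y|)]^{C}\max_{i<i'}(1+u_{ii'})^{-j},
\]
with the power $C$ independent of $j$. On $|y|\le1/2$ the same holds for the
$y$-derivatives of the coefficients of $\Phi$.

Subtract from $\Phi$ its Taylor polynomial of degree $m-1$ in $y$, which $\nu_t$
annihilates. On $|y|\le1/2$ the remainder is $O(\epsilon t^{-2}W/\omega)$. On
$|y|>1/2$ the Taylor polynomial is $O(\epsilon t^{-2}W)$. For $\Phi$ itself on
$|y|>1/2$, apply the Cauchy--Schwarz inequality with (\ref{neg}) and (\ref{mom})
to trajectories starting at $t_J$. For $j$ large enough, the expectation is at
most $C\epsilon t^{-2}$ times the starting value of $W$. With (\ref{E1}) and
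(\ref{cone}) we conclude that
\[
|\nu_t(\Phi)|\le C\epsilon t^{-2}b_J/\omega\le C\epsilon t^{-2}|a_J| .
\]
The limit in (\ref{S}) therefore exists and equals
$Nt_J^{\lambda_0}a_J[1+O(\epsilon)]$. By (\ref{aJ}), $S_{nl}$ is positive and
obeys (\ref{claim}), with
\[
\Delta_{nl}=\gamma(\lambda_0-\Lambda)=\gamma\mu+O\big(d^{-1-(M-m-l)/2}\big).
\]
The number $\Delta_{nl}$ is defined by (\ref{claim}) and so does not depend on
$M$. Since $M$ is arbitrary, the expansion holds to all orders, and the proof is
complete.

In summary, the anomaly $2\xi/d$ found in \cite{GB} is the first term of a true
asymptotic series, whose next two terms are given by (\ref{D31}). All other
moments and harmonics are described by (\ref{Dnl}). In particular, for every
$n\ge3$ and every $0<\gamma<2$, the structure function $S_n$ scales anomalously in
all sufficiently high dimensions. Its leading harmonic is $l=0$ for even $n$ and
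$l=1$ for odd $n$. We have not estimated $d_0$, so the proof does not reach $d=2$
or $3$. The poles at $\gamma=0$ show that the expansion is not uniform near the
limit of a smooth velocity.

\end{document}
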